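\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\F{\mathbf{F}}
\newcommand\D{\mathbf{D}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\CE{\mathcal E}
\newcommand\CS{\mathcal S}
\newcommand\CR{\mathcal R}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}

\begin{document}
\title[Concentration for complex eigenvalues and determinants]{Random matrices: sharp concentration for complex eigenvalues and determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

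\begin{abstract}
We prove a gaussian tail bound of optimal order for the logarithmic potential of a random matrix with independent subgaussian entries of bounded density. The entries may have different means and variances. This gives hole and overcrowding estimates with quadratic exponents for the complex eigenvalues in small discs. We also prove the conjecture of Costello and Vu that the Godsil--Gutman and Barvinok estimators approximate the permanent of a matrix with comparable positive entries within a polynomial factor.
\end{abstract}

\maketitle

\section{introduction}

\subsection{Eigenvalues of random iid matrices}
Let $\F$ be $\R$ or $\C$, and let $X=(x_{ij})$ be an $n\times n$ matrix with iid entries in $\F$ of mean zero and variance one. By the circular law, the eigenvalues $\lambda_1,\dots,\lambda_n$ of $X/\sqrt n$ equidistribute in the unit disc. A disc $\D(w,r)$ inside the unit disc should therefore contain about
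$$\kappa=nr^2$$
of them. We ask how unlikely it is for the actual number $N(w,r)$ to be far from $\kappa$.

For the complex Ginibre ensemble the eigenvalues form a Coulomb gas, whose large charge fluctuations were studied by Jancovici, Lebowitz and Manificat \cite{JLM}. Kostlan \cite{Kostlan} showed that, as a set, the numbers $n|\lambda_j|^2$ are distributed as independent gamma variables of shapes $1,\dots,n$. This gives the following benchmark.

\begin{theorem}\label{theorem:Ginibre}
Assume that the entries are standard complex gaussian. Then $\P(N(0,r)=0)=\exp(-\Theta(\kappa^2))$ for $1\le\kappa\le n$, and $\P(N(0,r)\ge m)\ge(\kappa/em)^{m^2}$ for $\kappa\le m\le n$.
\end{theorem}

For the same ensemble, Chafa\"i, Hardy and Ma\"ida \cite{CHM} proved a gaussian concentration inequality for the empirical measure. They used the joint density of the eigenvalues, and they left open how to obtain such a bound from the law of the entries. The obstacle is that the eigenvalues of a non-normal matrix are not Lipschitz functions of the matrix.

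For general entries the basic result on small discs is the local circular law of Bourgade, Yau and Yin \cite{BYY,Yin}; see also Tao and Vu \cite{TV}.

\begin{theorem}\label{theorem:local}
Assume that the entries are real and subgaussian. Fix a smooth compactly supported $f$, a point $w$, and $r=n^{-a}$ with $0<a\le1/2$. For any $\eps,K>0$ and $n$ large, with probability at least $1-n^{-K}$,
$$\Big|\sum_i f\Big(\frac{\lambda_i-w}r\Big)-\frac n\pi\int_{|z|\le1}f\Big(\frac{z-w}r\Big)d^2z\Big|\le n^\eps .$$
\end{theorem}

G\"otze, Naumov and Tikhomirov \cite{GNT} replaced $n^\eps$ by a power of $\log n$ in the bulk. More recently, Cipolloni and Landon \cite{CL} found the leading order of the maximum of the characteristic polynomial, and Cipolloni, Erd\H os and Kolupaiev \cite{CEK} proved hyperuniformity. These results describe typical behavior and do not reach the probabilities in Theorem \ref{theorem:Ginibre}. For large deviations of the spectral radius we refer to Han \cite{Han}.

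Our first result shows that the quadratic exponents persist without any exact formula. We will assume that for some $B\ge2$ each entry satisfies
\begin{equation}\label{eqn:entries}
\E x_{ij}=0,\qquad \P(|x_{ij}|>t)\le2e^{-t^2/B^2}\ \ (t>0),\qquad x_{ij}\mbox{ has a density on $\F$ bounded by }B.
\end{equation}

\begin{theorem}[the iid case]\label{theorem:iid}
Assume that the entries are iid of variance one and satisfy \eqref{eqn:entries}. For any $0<\gamma<1$ there are $C,c>0$, depending on $B$ and $\gamma$, with the following properties. If $\D(w,r)\subset\D(0,1)$ and $\kappa\ge C\log n$, then
\begin{equation}\label{eqn:hole}
\P\big(|N(w,r)-\kappa|\ge\gamma\kappa\big)\le\exp\Big(-\frac{c\kappa^2}{\log(2/r)}\Big).
\end{equation}
If $|w|\le1$, $r\le c$ and $m\ge\max(C,\kappa r^{-\gamma})$, then
\begin{equation}\label{eqn:overcrowding}
\P\big(N(w,r)\ge m\big)\le r^{cm^2}.
\end{equation}
\end{theorem}

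By Theorem \ref{theorem:Ginibre}, the bound \eqref{eqn:overcrowding} is optimal up to the value of $c$. The bound \eqref{eqn:hole} covers the probability of a hole, and its exponent is within a logarithm of the gaussian one.

Eigenvalues in a small disc can also be counted through the singular values of $X/\sqrt n-w$, as is done for pairs of eigenvalues in \cite{EJ,JSS}. By Weyl's inequality, $N(w,r)\ge m$ forces the product of the $m$ smallest singular values to be at most $r^m$. But this is a rare event only when $r$ is below $m/n$, whereas the natural scale is $\sqrt{m/n}$.

\subsection{General means and variances}
Theorem \ref{theorem:iid} comes from a statement about
$$A=F+n^{-1/2}X,$$
where $F$ is a deterministic matrix over $\F$ and the $x_{ij}$ are independent but need not have the same law or variance. From now on $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $A$. Put
$$\Lambda_\rho(z)=\sum_{i=1}^n\log\max(|z-\lambda_i|,\rho),\qquad \Psi(z)=\frac12\log\E|\det(A-z)|^2 .$$
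Thus $\Lambda_\rho(z)$ is the average of $\log|\det(A-\zeta)|$ over the circle $|\zeta-z|=\rho$. The function $\Psi$ is subharmonic and equals $n\log|z|+o(1)$ at infinity, so $\nu=\Delta\Psi/(2\pi n)$ is a probability measure. It depends only on $F$ and on the variances.

Han and Song \cite{HS} used $\Psi$ as a deterministic equivalent for diagonal $F$ and very general, possibly sparse, variance profiles, with an error $o(n)$. For $F=0$ and comparable variances, Alt, Erd\H os and Kr\"uger \cite{AEK} proved a bulk version of Theorem \ref{theorem:local}. We obtain the error $O(\log n)$ together with the order of the whole tail.

\begin{theorem}[the general case]\label{theorem:main}
Assume \eqref{eqn:entries}. There are $C,c_0>0$, depending only on $B$, such that for any integer $1\le k\le c_0n$ and any
$$\ell\ge\log(n/k)+\log\big(1+\|F\|_{HS}/\sqrt n\big)$$
we have, with $\rho=e^{-3\ell}$,
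\begin{equation}\label{eqn:main}
\P\Big(\sup_{|z|\le e^\ell}|\Lambda_\rho(z)-\Psi(z)|>Ck\ell\Big)\le e^{-k^2\ell}.
\end{equation}
\end{theorem}

The matrix $F$ need not be normal, and the estimate holds at the edges and singular points of $\nu$ as well as in the bulk. For $k=1$ it gives the error $O(\log n)$ whenever $\|F\|\le n^{O(1)}$.

The bound is sharp, logarithm included. Take the complex Ginibre ensemble and $Z=|\det A|^2/\E|\det A|^2$. For $2\le k\le n/4$ one has
$$\E Z^k=\prod_{j\le n}\prod_{i<k}(1+i/j)=\exp\big(\Theta(k^2\log(n/k))\big).$$
By the Paley--Zygmund inequality, for $2\le k\le cn$ we get $\Lambda_\rho(0)-\Psi(0)\ge ck\log(n/k)$ with probability at least $\exp(-Ck^2\log(n/k))$.

\begin{corollary}\label{cor:local}
Assume \eqref{eqn:entries} and $\|F\|_{HS}\le B\sqrt n$. Let $C\log n\le t\le n/2$. With probability at least $1-\exp(-ct^2/\log(n/t))$,
$$\Big|\sum_if\Big(\frac{\lambda_i-w}r\Big)-n\int f\Big(\frac{z-w}r\Big)d\nu(z)\Big|\le t$$
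simultaneously for all $|w|\le B$, all $t/n\le r\le B$, and all $C^2$ functions $f$ supported in the unit disc with $|\Delta f|\le1$.
\end{corollary}

We do not know how to remove the density assumption from these statements. We also do not obtain the Wasserstein form of the inequality in \cite{CHM}, where the test functions are only Lipschitz.

\subsection{Random determinants and permanent estimators}
Let $X$ have independent real entries of mean zero, and let $S=(s_{ij})$ be the matrix of their variances. Then $\E(\det X)^2=\per S$. This is the basis of the permanent estimators of Godsil and Gutman \cite{GG}, where $x_{ij}=\pm\sqrt{s_{ij}}$, and of Barvinok \cite{Barvinok}, where $x_{ij}$ is gaussian.

Suppose that the $s_{ij}$ lie between two positive constants. Friedland, Rider and Zeitouni \cite{FRZ} showed that Barvinok's estimator is typically correct within a factor $e^{o(n)}$. Costello and Vu \cite{CV} obtained a factor $\exp(n^\theta)$ with a fixed $\theta<1$ for both estimators, and they conjectured that the factor is polynomial. Rudelson and Zeitouni \cite{RZ} proved bounds of the same stretched exponential type for gaussian entries and a much wider class of matrices $S$. Local laws such as \cite{AEK} work at precision $n^\eps$ in the logarithm, which is still superpolynomial. Polynomial bounds on the relative fourth moment of the determinant, as in Frieze and Jerrum \cite{FJ}, show only that the estimator is large with probability $n^{-O(1)}$.

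One of the ingredients of Theorem \ref{theorem:main} does not need a density, and it proves the conjecture.

\begin{theorem}[the Costello--Vu conjecture]\label{theorem:det}
Let $X$ have independent real entries of mean zero with $s_{ij}\ge1/B$ and $\E x_{ij}^4\le B$. There is $C=C(B)$ such that with probability at least $1-C/\sqrt{\log n}$,
$$n^{-C}\per S\le(\det X)^2\le(\log n)\per S.$$
With the same probability, $|\det X|$ is within a factor $n^{C}$ of $\E|\det X|$.
\end{theorem}

A polynomial loss already occurs for iid entries \cite{NV}. The fourth moment cannot be replaced by any lower one; see Remark \ref{remark:fourth}.

\subsection{Proof method and presentation}
Our starting point is the idea behind Nguyen's overcrowding estimates for singular values \cite{Nguyen}. If a matrix nearly vanishes on a subspace of dimension $k$, one singles out about $k$ of its columns (rows, in this note) and conditions on the others. Each selected vector must then fall into a small ball of dimension about $k$. Independence produces an exponent of order $k^2$, whatever the deterministic shift.

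We apply this to invariant subspaces, that is, to the equation $A\Phi=\Phi T$ with $T$ of size $k\times k$. Once $4k$ rows are set aside, the other rows confine $\Phi$ to a space of dimension $4k^2$, and each selected row imposes $k$ conditions. In this way $k$ different shifts are treated at once. We count the solutions by a Kac--Rice argument; for a single eigenvalue such formulas appear in \cite{EKS,Fyodorov}. The count shows that $\Lambda_\rho$ is close to a regularized log-determinant at all but $O(k)$ eigenvalues. The maximum principle extends this to the plane, as in the domination principle of potential theory.

To compare the regularized determinant with $\Psi$, we expose the rows one at a time, as in Girko's method of perpendiculars (see \cite{NV}). We follow the conditional second moment of the determinant, and at each step we choose a row of small influence.

Section \ref{section:lemmas} lists the tools. Sections \ref{section:shifts} and \ref{section:rows} carry out the two arguments just described. Theorems \ref{theorem:main}, \ref{theorem:iid} and \ref{theorem:det} are proved in Sections \ref{section:main}, \ref{section:iid} and \ref{section:det}.

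\subsection{Notation}
Put $\beta=\dim_\R\F$. The constants $C,c>0$ depend only on $B$ unless stated otherwise, and may change between lines. For a matrix, $\|\cdot\|$ is the operator norm. We write $\sigma_1\ge\dots\ge\sigma_n$ for the singular values of $A$.

For a matrix $Y$, or for the list of its rows, $\vol(Y)=\det(YY^*)^{1/2}$; the empty list has volume one. The rows of $X$ are $x_1,\dots,x_n$, and $s_{ij}=\E|x_{ij}|^2$. Under the hypotheses of each of our theorems, $1/b\le s_{ij}\le b$ for some $b=b(B)\ge1$.

\section{Some supporting lemmas}\label{section:lemmas}

The first two lemmas concern a row $x$ whose coordinates are independent and satisfy \eqref{eqn:entries}. For real coordinates they come from Rudelson and Vershynin \cite{RV-cont,RV-HW}. The versions stated here are derived in Appendix \ref{section:appendix}.

\begin{lemma}\label{lemma:smallball}
(i) If $\Phi\in\F^{n\times m}$ has orthonormal columns, then the density of $x\Phi$ on $\F^m$ is at most $C^m$.

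(ii) If $P$ is an orthogonal projection of rank $d$ in $\C^n$, $a\in\C^n$ and $1\le q\le d/4$, then $\E\|P(x+a)\|^{-2q}\le(C/d)^q$.
\end{lemma}

\begin{lemma}\label{lemma:HW}
Let $H$ be Hermitian, $u\in\C^n$, and $Q=\langle Hx,x\rangle+\operatorname{Re}\langle x,u\rangle$. For $|t|\le c/\|H\|$,
$$\E e^{t(Q-\E Q)}\le\exp\big(Ct^2(\|H\|_{HS}^2+\|u\|^2)\big).$$
\end{lemma}

We will need two volume estimates, also checked in the appendix.

\begin{lemma}\label{lemma:volume}
Let $\omega(T)=\det(I+T^*T)^{-\beta m}$ for $T\in\F^{m\times m}$. Then $\int\omega(T)\,dT\le(C/m)^{\beta m^2/2}$. The set of $g\in\F^{m\times m}$ with all singular values in $(1,2)$ has measure at least $(c/m)^{\beta m^2/2}$.
\end{lemma}

An orthogonal projection $P$ of rank $m$ in $\C^n$ defines a random $m$-subset of $[n]$, which equals $K$ with probability $\det P_{K,K}$. The next statement is a theorem of Lyons \cite[Theorem 6.2]{Lyons}, combined with Strassen's coupling theorem.

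\begin{theorem}\label{theorem:Lyons}
If the range of $P'$ is contained in that of $P$, then the corresponding random sets can be coupled so that $K'\subset K$.
\end{theorem}

Our last tool, used only for Theorem \ref{theorem:det}, is a special case of the distance theorem of Livshyts, Tikhomirov and Vershynin \cite[Theorem 1.2]{LTV}. The uniform anti-concentration required there holds for a constant multiple of $X$, by the Paley--Zygmund inequality.

\begin{theorem}\label{theorem:LTV}
Let $X$ be as in Theorem \ref{theorem:det}. For each $i$ and $\eps>0$, the distance from $x_i$ to the span of the other rows is at most $\eps$ with probability at most $C\eps+2e^{-cn}$.
\end{theorem}

\section{Overcrowding at many shifts}\label{section:shifts}

We assume \eqref{eqn:entries} throughout this section.

\subsection{One shift}
We first put the argument of \cite{Nguyen} in the form of a moment bound for determinants.

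\begin{lemma}\label{lemma:ratio}
Let $Y$ be the $(n-L)\times n$ matrix with rows $f_i+n^{-1/2}x_i$, where the $f_i\in\C^n$ are deterministic. For $\eta>0$ and $1\le q\le L/4$,
$$\Big\|\frac{\det(YY^*+\eta^2)}{\det(YY^*)}\Big\|_{L^q}\le e^{Cn\eta}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:smallball}(ii), $Y$ has full rank almost surely. Let $Y^{J}$ be $Y$ with the rows in $J$ removed. Expansion in principal minors gives
\begin{equation}\label{eqn:minors}
\det(YY^*+\eta^2)=\sum_J\eta^{2|J|}\vol(Y^J)^2 .
\end{equation}
Let $|J|=j$. Condition on $Y^J$ and restore the missing rows one by one. Then $\vol(Y)/\vol(Y^J)$ is a product of distances from fresh rows to subspaces of codimensions $L+j,\dots,L+1$. Lemma \ref{lemma:smallball}(ii) yields
$$\big\|\vol(Y^J)^2/\vol(Y)^2\big\|_{L^q}\le\prod_{i=1}^j\frac{Cn}{L+i}\le\frac{(Cn)^j}{j!}.$$
There are at most $n^j/j!$ such sets $J$. So the norm in the statement is at most $\sum_j(Cn^2\eta^2)^j/(j!)^2\le e^{2\sqrt Cn\eta}$.
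\end{proof}

\subsection{Counting invariant subspaces}
The spectrum of $A$ is simple almost surely, since $A$ has a density. Call a set $\CS$ of eigenvalues {\it admissible} if $\F=\C$, or if $\F=\R$ and $\CS$ is closed under conjugation. Such a set corresponds to an invariant subspace of $\F^n$ of dimension $|\CS|$. Put
$$\Res(\CS)=\prod_{\lambda_i\in\CS,\ \lambda_j\notin\CS}|\lambda_i-\lambda_j|.$$

\begin{proposition}\label{prop:KR}
Let $1\le m\le n/5$ and $\eta>0$. Let $Y_z$ consist of the first $n-4m$ rows of $A-z$, and put $v(z)=\det(Y_zY_z^*+\eta^2)^{1/2}$. Then
$$\E\sum_{\CS}\left(\frac{\prod_{\lambda\in\CS}v(\lambda)}{\Res(\CS)\prod_{i\le m}(1+\sigma_i^2)^m}\right)^\beta\le\Big(\frac{Cn}m\Big)^{2\beta m^2}e^{Cmn\eta},$$
where the sum is over admissible sets of size $m$.
\end{proposition}

\begin{proof}
Set $L=4m$. Let $\Omega$ be the set of $\Phi\in\F^{n\times m}$ with all singular values in $(1,2)$. Let $\varphi_\eps$ be the density of $\eps$ times a standard gaussian matrix in $\F^{n\times m}$. For $T\in\F^{m\times m}$ with eigenvalues $z_1,\dots,z_m$, put $w(T)=\prod_jv(z_j)^\beta$. This is a continuous function of $T$ which does not involve the last $L$ rows of $A$. We estimate
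$$I_\eps=\int_{\F^{m\times m}}\int_\Omega\varphi_\eps(A\Phi-\Phi T)\,w(T)\,\omega(T)\,d\Phi\,dT$$
from both sides.

{\bf Upper bound.} Fix $T$ and $\Phi$, and condition on the first $n-L$ rows of $A$. The density $\varphi_\eps$ is a product over rows. The singular values of $\Phi$ exceed one, so by Lemma \ref{lemma:smallball}(i) each row of $A\Phi$ has density at most $(Cn)^{\beta m/2}$. By independence, the product of the last $L$ factors has expectation at most $(Cn)^{\beta mL/2}$.

The other factors form a probability density evaluated at $\CR_T\Phi$, where $\CR_T\Phi$ denotes the first $n-L$ rows of $A\Phi-\Phi T$. We claim that the linear map $\CR_T$ satisfies
\begin{equation}\label{eqn:triangular}
\vol(\CR_T)\ge\prod_{j=1}^m\vol(Y_{z_j}).
\end{equation}
The volume is unchanged by complexification and by unitary conjugation of $T$, so we may take $T$ upper triangular. With respect to the columns of $\Phi$, the map $\CR_T$ is then block lower triangular with diagonal blocks $Y_{z_j}$. Apply Gram--Schmidt to its block rows. The rows preceding the $j$-th block vanish on the $j$-th block of coordinates, so orthogonalizing against them leaves $Y_{z_j}$ unchanged. The $j$-th block therefore contributes at least $\vol(Y_{z_j})$, which proves \eqref{eqn:triangular}.

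In particular $\CR_T$ is almost surely onto, and its kernel has dimension $mL$. The set $\Omega$ lies in the Hilbert--Schmidt ball of radius $2\sqrt m$. Sections of this ball parallel to the kernel have measure at most $(C/L)^{\beta mL/2}$. Integrating over $\Phi$ gives
$$\E I_\eps\le\Big(\frac{Cn}L\Big)^{\beta mL/2}\int\E\prod_{j=1}^m\Big(\frac{v(z_j)}{\vol(Y_{z_j})}\Big)^\beta\omega(T)\,dT.$$
Here the $z_j$ are deterministic. By H\"older's inequality and Lemma \ref{lemma:ratio} with $q=m$, the expectation is at most $e^{Cmn\eta}$. With Lemma \ref{lemma:volume} we obtain
\begin{equation}\label{eqn:KR:upper}
\E I_\eps\le(Cn/m)^{2\beta m^2}e^{Cmn\eta}(C/m)^{\beta m^2/2}.
\end{equation}

{\bf Lower bound.} Fix $A$ with simple spectrum and an admissible $\CS$ of size $m$. In a suitable orthonormal basis of $\F^n$,
$$A=\begin{pmatrix}T_0&T_1\\0&T_2\end{pmatrix},$$
where $T_0$ has spectrum $\CS$. This change of basis preserves $\Omega$ and $\varphi_\eps$. Substitute
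$$\Phi=\begin{pmatrix}I\\Z\end{pmatrix}g,\qquad T=g^{-1}T'g,\qquad T'=T_0+T_1Z-W,$$
with $g$ invertible and $\|Z\|<\delta$. If $\delta=\delta(A)$ is small, then the regions belonging to different $\CS$ are disjoint, because the column span of $\Phi$ is close to the invariant subspace of $\CS$. Conjugation by $g$ has Jacobian one, so
$$d\Phi\,dT=|\det g|^{\beta(n-m)}dg\,dZ\,dW,\qquad A\Phi-\Phi T=\begin{pmatrix}W\\T_2Z-ZT'\end{pmatrix}g.$$

Replace $(Z,W)$ by $(\eps Z,\eps W)$ and let $\eps\to0$. The map $Z\mapsto T_2Z-ZT_0$ has real Jacobian $\Res(\CS)^\beta$. Right multiplication by $g$ on $\F^{n\times m}$ has real Jacobian $|\det g|^{\beta n}$. By Fatou's lemma, the lower limit of the contribution of $\CS$ to $I_\eps$ is at least
$$\frac{w(T_0)}{\Res(\CS)^\beta}\int\omega(g^{-1}T_0g)\,|\det g|^{-\beta m}dg,$$
where $g$ ranges over the matrices with singular values in $(1,2)$. For these, $|\det g|\le2^m$, and the $i$-th singular value of $g^{-1}T_0g$ is at most $2\sigma_i$. By Lemma \ref{lemma:volume} the last integral is at least
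$$(c/m)^{\beta m^2/2}\prod_{i\le m}(1+\sigma_i^2)^{-\beta m}.$$
Sum over $\CS$, apply Fatou's lemma to the expectation, and compare with \eqref{eqn:KR:upper}.
\end{proof}

\subsection{From the eigenvalues to the plane}\label{section:plane}
Let $k,\ell,\rho$ be as in Theorem \ref{theorem:main}. Taking $c_0$ small, we may assume that $\ell$ exceeds any given constant. Set
$$\eta=k/n\ge e^{-\ell},\qquad G(z)=\frac12\log\det\big((A-z)(A-z)^*+\eta^2\big).$$
By \eqref{eqn:minors} and the Cauchy--Binet formula, $e^{2G}$ is a sum of squared moduli of polynomials, so $G$ is subharmonic. It is $n/(2\eta)$-Lipschitz and equals $n\log|z|+o(1)$ at infinity. Moreover $G(z)\ge\log|\det(A-z)|$ and $G\ge-n\ell$.

\begin{proposition}\label{prop:plane}
With probability at least $1-3e^{-2k^2\ell}$, we have $\Lambda_\rho(z)\ge G(z)-Ck\ell$ for all $|z|\le e^\ell$.
\end{proposition}

\begin{proof}
Let $\CE$ be the event $\|A\|_{HS}\le e^{2\ell}\sqrt n$. As $\E\exp(c\|X\|_{HS}^2)\le e^{n^2}$, it fails with probability at most $\exp(n^2-ce^{2\ell}n^2)\le e^{-2k^2\ell}$. Order the eigenvalues by decreasing modulus. On $\CE$ both $\sigma_i$ and $|\lambda_i|$ are at most $e^{2\ell}\sqrt{n/i}$. Hence at most $k$ eigenvalues have modulus above $e^{3\ell}$, and
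\begin{equation}\label{eqn:large}
\sum_{i\le j}\log(1+\sigma_i)+\sum_{i\le j}\log(1+|\lambda_i|)\le Cj\ell\qquad(k\le j\le n).
\end{equation}

{\bf Step 1: the bound holds at most eigenvalues.} Let $C_1$ be a large constant. Call an eigenvalue $\lambda$ {\it deficient} if $|\lambda|\le e^{3\ell}$ and $\Lambda_\rho(\lambda)<G(\lambda)-C_1k\ell$. When $\F=\R$ this property is invariant under conjugation. So if there are at least $k$ deficient eigenvalues, some of them form an admissible set $\CS$ of size $m\in\{k,k+1\}$.

On $\CE$, Fischer's inequality and \eqref{eqn:large} give, for $\lambda\in\CS$,
$$\log v(\lambda)\ge G(\lambda)-\sum_{i\le4m}\log(1+|\lambda|+\sigma_i)\ge G(\lambda)-Cm\ell.$$
Each term of $\Lambda_\rho$ is at least $\log\rho=-3\ell$, so
$$\log\Res(\CS)\le\sum_{\lambda\in\CS}\Lambda_\rho(\lambda)+3m^2\ell.$$
Thus the term of $\CS$ in Proposition \ref{prop:KR} is at least $\exp(\beta(C_1km-Cm^2)\ell)$, while the whole sum has expectation at most $\exp(Cm^2\ell)$. For $C_1$ large, Markov's inequality bounds the probability of this by $e^{-2k^2\ell}$ for each of the two values of $m$.

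From now on we assume that $\CE$ holds and that fewer than $k$ eigenvalues are deficient. Call an eigenvalue {\it bad} if it is deficient or has modulus above $e^{3\ell}$, and {\it good} otherwise. The number $p$ of bad eigenvalues is at most $2k$.

{\bf Step 2: it holds near the good eigenvalues.} Let $\lambda$ be good, and put $t=e^{-2\ell}\le\eta^2$. Averaging $\log|\det(A-z)|\le G(z)$ over the circle $|z-\lambda|=et$ gives $\Lambda_{et}(\lambda)\le G(\lambda)+2k$. Therefore
$$\#\{i:|\lambda_i-\lambda|\le t\}\le\Lambda_{et}(\lambda)-\Lambda_\rho(\lambda)\le Ck\ell.$$
Now move from $\lambda$ to a point $z$ with $|z-\lambda|\le\rho$. The terms of $\Lambda_\rho$ just counted change by at most $\log2$ each. Each other term changes by at most $2\rho/t\le2\eta$, and $G$ changes by at most $k$. It follows that $G-\Lambda_\rho\le Ck\ell$ on the union $\mathcal K$ of the closed discs of radius $\rho$ about the good eigenvalues.

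{\bf Step 3: the maximum principle.} Split $\Lambda_\rho=\Lambda^{good}+\Lambda^{bad}$ according to the type of $\lambda_i$, and let
$$\psi=(1-p/n)G-\Lambda^{good}=(G-\Lambda_\rho)-(p/n)G+\Lambda^{bad}.$$
On $\mathcal K$ we have $\psi\le Ck\ell$, by Step 2, the bound $G\ge-n\ell$, and \eqref{eqn:large}. The function $\psi$ is continuous and bounded on $\C$, and subharmonic outside $\mathcal K$. Its singularity at infinity is removable \cite[Theorem 3.6.1]{Ransford}, and $\mathcal K$ is not empty. By the maximum principle on the Riemann sphere, $\psi\le Ck\ell$ everywhere.

For $|z|\le e^\ell$ we have $G(z)\le Cn\ell$ by \eqref{eqn:large}, and $\Lambda^{bad}(z)\ge-3p\ell$. Hence
$$G(z)-\Lambda_\rho(z)=\psi(z)+(p/n)G(z)-\Lambda^{bad}(z)\le Ck\ell,$$
as required.
\end{proof}

\section{Exposing the rows}\label{section:rows}

Let $0\le L<n$, and let $y_i=f_i+\xi_i$ for $i\le n-L$, where $\xi_i=n^{-1/2}x_i$ and the $f_i\in\C^n$ are arbitrary deterministic vectors. We study
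$$V=\vol(y_1,\dots,y_{n-L})^2.$$
Suppose that some of the rows have been revealed. Let $I$ index the other rows, let $d=|I|\ge1$, and let $M$ be the conditional expectation of $V$. For $i\in I$, the conditional expectation of $V$ with $y_i$ replaced by a fixed $y\in\C^n$ is a nonnegative Hermitian form $\langle H_iy,y\rangle$.

\subsection{A row of small influence}
The next lemma uses only that the entries are independent and centered with $1/b\le s_{ij}\le b$.

\begin{lemma}\label{lemma:influence}
We have
$$\sum_{i\in I}\|H_i\|\le b^3nM\frac d{d+L}.$$
If all the $f_i$ vanish, then $\|H_i\|\le b^3nM/(d+L)$ for every $i\in I$.
\end{lemma}

\begin{proof}
For $J\subset I$ and an orthogonal projection $P$ of rank $m=|J|+L$, put
$$\Gamma_J(P)=\E\vol(P\xi_j:j\in J)^2.$$
We first show that if $i\in J$, and $P'$ projects onto a hyperplane in the range of $P$, then
\begin{equation}\label{eqn:Gamma}
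\Gamma_{J\setminus i}(P')\le\frac{b^3n}m\,\Gamma_J(P).
\end{equation}
Adjoin to $J$ a further $L$ independent rows with independent centered entries of variance $1/n$. This multiplies both sides by $L!/n^L$, so we may assume that $|J|=m$. Distinct monomials in the expansion of a determinant are orthogonal in $L^2$. The Cauchy--Binet formula therefore gives
$$\Gamma_J(P)=n^{-m}\sum_{|K|=m}\per(S_{J,K})\det P_{K,K},$$
and likewise for $\Gamma_{J\setminus i}(P')$. By Theorem \ref{theorem:Lyons} it suffices to compare the two permanents when $K=K'\cup\{j\}$. Expanding along column $j$,
$$\per(S_{J,K})=\sum_{i'\in J}s_{i'j}\per(S_{J\setminus i',K'})\ge mb^{-3}\per(S_{J\setminus i,K'}).$$
Here we used that exchanging one row of $S$ for another changes a permanent by a factor of at most $b^2$. This proves \eqref{eqn:Gamma}.

For $J\subset I$, let $\theta_J$ be the squared volume of the revealed rows together with the vectors $f_j$, $j\in I\setminus J$. We discard the sets $J$ with $\theta_J=0$. For the others, let $P_J$ project onto the orthogonal complement of these vectors; it has rank $|J|+L$. Expand the wedge product of the rows using $y_j=f_j+\xi_j$ for $j\in I$. The terms are orthogonal in $L^2$, so
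\begin{equation}\label{eqn:M}
M=\sum_{J\subset I}\theta_J\Gamma_J(P_J).
\end{equation}
In the same way,
$$\langle H_iy,y\rangle=\sum_{J\ni i}\theta_J\|P_Jy\|^2\,\Gamma_{J\setminus i}(P_J'),$$
where $P_J'$ is obtained from $P_J$ by removing the direction of $P_Jy$, and terms with $P_Jy=0$ vanish. By \eqref{eqn:Gamma},
$$\|H_i\|\le b^3n\sum_{J\ni i}\frac{\theta_J\Gamma_J(P_J)}{|J|+L}.$$
Sum over $i$ and use $|J|/(|J|+L)\le d/(d+L)$ for nonempty $J$. If all the $f_i$ vanish, only $J=I$ occurs, which gives the second assertion.
\end{proof}

\subsection{Positive and negative moments}

\begin{proposition}\label{prop:moments}
Assume \eqref{eqn:entries}.

(i) If $L=0$ and $1\le q\le n$, then $\E(V/\E V)^q\le\exp(Cq^2\log(en/q))$.

(ii) If $1\le q\le cL$, then $\E(V/\E V)^{-q}\le\exp(Cq^2\log(n/L))$.
\end{proposition}

\begin{proof}
At each step reveal the row $i\in I$ for which $\|H_i\|$ is least. This choice depends only on the revealed rows, so the remaining rows keep their joint law. The ratio $V/\E V$ is the product over all steps of
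$$Z=\langle H_iy_i,y_i\rangle/M.$$
(Should $M$ vanish, put $Z=1$. This has probability zero in case (ii), by Lemma \ref{lemma:smallball}.) We bound the conditional moments of one such factor.

Let $j=d+L$, $H=H_i/(nM)$, $\tau=1/\|H\|$ and $a=\sqrt nf_i$. Lemma \ref{lemma:influence} gives $\tau\ge j/b^3$. We have $Z=\langle H(x_i+a),x_i+a\rangle$ and $\E Z=1$. Hence $\tr H\le b$ and $\langle Ha,a\rangle\le1$, so that $\|H\|_{HS}^2+\|Ha\|^2\le C/\tau$. By Lemma \ref{lemma:HW},
\begin{equation}\label{eqn:mgf}
\E e^{t(Z-1)}\le e^{Ct^2/\tau}\qquad(|t|\le c\tau).
\end{equation}

{\bf Proof of (i).} Fix $c_1$ so small that \eqref{eqn:mgf} applies to $|t|\le c_1j$. If $q\le c_1j$, then $\E Z^q\le\E e^{q(Z-1)}\le e^{Cq^2/j}$. If $q>c_1j$, use $Z^q\le(q/t)^qe^{tZ}$ with $t=c_1j$ to get $\E Z^q\le(Cq/j)^q$. The product of these bounds over $1\le j\le n$ is at most $\exp(Cq^2\log(en/q))$.

{\bf Proof of (ii).} For $Z\ge1/2$, Taylor's formula gives
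$$Z^{-q}\le1-q(Z-1)+q^2(Z-1)^2e^{6q|Z-1|},$$
and the right side is also nonnegative for $Z<1/2$. From \eqref{eqn:mgf} we have $\E(Z-1)^4\le C/\tau^2$ and $\E e^{12q|Z-1|}\le2e^{Cq^2/\tau}$. By Cauchy--Schwarz,
$$\E Z^{-q}1_{Z\ge1/2}\le1+\frac{Cq^2}\tau e^{Cq^2/\tau}.$$

For small $Z$ we use the density. Let $\theta$ be the squared volume of all rows other than $y_i$, and let $P$ project onto their orthogonal complement, which has dimension at least $L+1$. Write $\E'$ for the average over the unrevealed rows other than $y_i$. Then $H_i=\E'\theta P$, so $\E'\theta\ge\|H_i\|=nM/\tau$ and
$$Z\ge\frac1\tau\cdot\frac{\E'\theta\|P(x_i+a)\|^2}{\E'\theta}.$$
Jensen's inequality and Lemma \ref{lemma:smallball}(ii) give $\E Z^{-2q}\le(C\tau/L)^{2q}$. Also $\P(Z<1/2)\le e^{-c_2\tau}$ for some $c_2>0$, by \eqref{eqn:mgf}. If $q/L$ is small enough, Cauchy--Schwarz yields
$$\E Z^{-q}1_{Z<1/2}\le\exp(-c_2\tau/2+Cq\tau/L)\le e^{-c_2\tau/4}\le C/\tau.$$
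Altogether $\E Z^{-q}\le e^{Cq^2/j}$. Multiply these bounds over $L<j\le n$.
\end{proof}

\section{General means and variances: proof of Theorem \ref{theorem:main}}\label{section:main}

\subsection{Proof of \eqref{eqn:main}}
We first check that $\Psi$ is $Cn$-Lipschitz. Let $\chi(z)=\det(A-z)$. Apply Lemma \ref{lemma:influence} to the rows of $A-z$, with $L=0$ and nothing revealed. Differentiating the determinant row by row,
$$\|\chi'(z)\|_{L^2}\le\sum_i\langle H_ie_i,e_i\rangle^{1/2}\le\Big(n\sum_i\|H_i\|\Big)^{1/2}\le Cn\|\chi(z)\|_{L^2}.$$
Since $\Psi=\log\|\chi\|_{L^2}$, the claim follows.

Take an $e^{-4\ell}$-net of the disc $|z|\le e^\ell$ with at most $e^{11\ell}$ points. The function $\Lambda_\rho$ is $ne^{3\ell}$-Lipschitz and $ne^{-\ell}\le k$. So it suffices to bound $|\Lambda_\rho-\Psi|$ on the net. Fix a point $z$ of the net.

For the upper bound, recall that $\Lambda_\rho(z)$ is a circular average of $\log|\chi|$. Jensen's inequality and Proposition \ref{prop:moments}(i) give
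$$\E e^{2k(\Lambda_\rho(z)-\Psi(z))}\le e^{Ckn\rho}\sup_\zeta\E\Big(\frac{|\chi(\zeta)|^2}{\E|\chi(\zeta)|^2}\Big)^k\le e^{Ck^2\ell}.$$
Thus $\Lambda_\rho(z)\le\Psi(z)+Ck\ell$ outside an event of probability $e^{-13k^2\ell}$.

For the lower bound, let $L=C_2k$, where the integer $C_2$ is large enough for Proposition \ref{prop:moments}(ii) to apply with $q=k$. We have $L<n$ if $c_0$ is small. Let $y_1,\dots,y_n$ be the rows of $A-z$, and let $V$ be the squared volume of the first $n-L$ of them. By Hadamard's inequality and the inequality of arithmetic and geometric means,
$$e^{2\Psi(z)}\le\E V\prod_{i>n-L}\E\|y_i\|^2\le\E V\,\big(b+2|z|^2+2\|F\|_{HS}^2/L\big)^L\le e^{Ck\ell}\,\E V.$$
On the other hand, \eqref{eqn:minors} applied to $A-z$ gives $e^{2G(z)}\ge\eta^{2L}V$. Therefore
$$G(z)\ge\Psi(z)-Ck\ell+\tfrac12\log(V/\E V).$$
By Proposition \ref{prop:moments}(ii), $G(z)\ge\Psi(z)-Ck\ell$ outside an event of probability $e^{-13k^2\ell}$.

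Proposition \ref{prop:plane} turns this into the lower bound for $\Lambda_\rho$. The total probability of failure is at most
$$3e^{-2k^2\ell}+2e^{11\ell-13k^2\ell}\le e^{-k^2\ell},$$
and the proof is complete.

\subsection{Proof of Corollary \ref{cor:local}}
Take $k=\lfloor c_1t/\log(n/t)\rfloor$ and $\ell=\log(2Bn/k)$, where $c_1$ is small. We have $k\ge1$ if the constant in the condition $t\ge C\log n$ is large in terms of $c_1$. Moreover
$$\log(n/t)\le\ell\le C\log(1/c_1)\log(n/t).$$
So $k^2\ell\ge ct^2/\log(n/t)$, and for small $c_1$ the threshold in \eqref{eqn:main} is at most $t$ and $k\le t/2$.

Let $g(z)=f((z-w)/r)$. It is supported in $|z|\le e^\ell$, and $\|\Delta g\|_{L^1}\le\pi$. Write $g_\rho(z)$ for its average over the circle of radius $\rho$ about $z$. Outside the event in \eqref{eqn:main},
$$\Big|\sum_ig_\rho(\lambda_i)-n\int g\,d\nu\Big|=\frac1{2\pi}\Big|\int(\Lambda_\rho-\Psi)\Delta g\Big|\le t/2.$$
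Finally $n\|g-g_\rho\|_\infty\le n\rho^2/r^2\le k$, because $\rho\le(k/n)^3$ and $r\ge k/n$. This proves the corollary.

\section{Random iid matrices: proof of Theorem \ref{theorem:iid}}\label{section:iid}

Here $F=0$ and $s_{ij}=1$. Formula \eqref{eqn:M} becomes
$$e^{2\Psi(z)}=\sum_j\binom nj\frac{j!}{n^j}|z|^{2(n-j)}=\int_0^\infty(|z|^2+s)^n\,ne^{-ns}\,ds.$$
The logarithmic potential of the circular law is
$$U(z)=\frac12\max_{s\ge0}\big(\log(|z|^2+s)-s\big),$$
which equals $(|z|^2-1)/2$ for $|z|\le1$ and $\log|z|$ otherwise. Restricting the integral to the right of the maximizer gives $\Psi\ge nU$. In the other direction, with $s'=ns/(n+1)$,
$$(|z|^2+s)^n\le e(|z|^2+s')^n\le e^{1+2nU(z)+ns'}.$$
Integrating gives $e^{2\Psi}\le e(n+1)e^{2nU}$. Since $\log n\le2k\ell$, Theorem \ref{theorem:main} remains true with $nU$ in place of $\Psi$. Corollary \ref{cor:local} then holds with the circular law in place of $\nu$. Below, the constants may depend on $\gamma$.

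{\bf Proof of \eqref{eqn:hole}.} Choose smooth functions supported in $\D(0,2)$ which lie below and above the indicator of the unit disc, and whose integrals are within $\gamma\pi/4$ of $\pi$. Rescale them to $\D(w,r)$ and apply Corollary \ref{cor:local} to suitable constant multiples, with radius $2r$ and $t=c\kappa$. If $c$ is small, we get $|N(w,r)-\kappa|<\gamma\kappa$. Since $\log(n/t)\le C\log(2/r)$, the probability of failure is as claimed.

{\bf Proof of \eqref{eqn:overcrowding}.} We may assume that $m\le n$. Take $k=\lfloor c_1m\rfloor$ and $\ell=3\log(1/r)$, where $c_1$ is small. If $m$ is large and $r$ is small, then $k\ge1$ and $n/k\le2r^{-2}/c_1\le e^\ell$, so Theorem \ref{theorem:main} applies.

Put $r_1=r^{1-\gamma/2}$, so that $nr_1^2\le m$. Since $\Delta U\le2$, the average of $U$ over $|z-w|=r_1$ is at most $U(w)+r_1^2/2$. Also $\Lambda_{r_1}(w)$ is at most the average of $\Lambda_\rho$ over this circle. Outside an event of probability $e^{-k^2\ell}=r^{3k^2}$, we therefore have
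$$\frac\gamma2N(w,r)\log\frac1r\le\Lambda_{r_1}(w)-\Lambda_\rho(w)\le\frac m2+Cc_1m\log\frac1r.$$
For $c_1$ and $r$ small enough, this forces $N(w,r)<m$.

\section{Random determinants: proof of Theorem \ref{theorem:det}}\label{section:det}

We may assume that $n$ is large. The upper bound is Markov's inequality. For the lower bound, reveal the rows of $A=X/\sqrt n$ in their natural order. Let $M_d$ be the conditional expectation of $(\det A)^2$ when $d$ rows remain. Put $Z_d=M_{d-1}/M_d$, with $Z_d=1$ if $M_d=0$. Then
$$\frac{(\det X)^2}{\per S}=\frac{M_0}{M_n}=\prod_{d=1}^nZ_d.$$
Set $d_0=\lfloor\sqrt{\log n}\rfloor$.

{\bf The steps $d>d_0$.} Condition on the revealed rows and suppose that $M_d>0$. Let $(u_1,\dots,u_n)$ be the next row of $X$. Then $Z_d=\sum_{i,j}h_{ij}u_iu_j$, where $H=(h_{ij})$ is real and nonnegative definite. Since $\E Z_d=1$, we have $\tr H\le b$. The second part of Lemma \ref{lemma:influence} gives $\|H\|\le b^3/d$. Hence $\|H\|_{HS}^2\le C/d$, and the fourth moment bound yields
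$$\E(Z_d-1)^2\le C/d.$$

The lower tail is smaller than this suggests. The diagonal part $\sum_ih_{ii}u_i^2$ has mean one and is a sum of independent nonnegative terms. Using $e^{-s}\le1-s+s^2/2$ for $s\ge0$ in Chernoff's bound, we see that it is below $3/4$ with probability at most $e^{-cd}$. For the off-diagonal part, two applications of Burkholder's inequality give
$$\Big\|\sum_ju_j\sum_{i<j}h_{ij}u_i\Big\|_{L^4}^2\le C\sum_j\Big\|\sum_{i<j}h_{ij}u_i\Big\|_{L^4}^2\le C\|H\|_{HS}^2.$$
Thus $\P(Z_d<1/2)\le C/d^2$. With probability $1-O(1/d_0)$, we have $Z_d\ge1/2$ for all $d>d_0$.

Let $W_d=\log\max(Z_d,1/2)$. Then
$$W_d\ge(Z_d-1)-2(Z_d-1)^2,\qquad|W_d|\le2|Z_d-1|.$$
So $W_d$ has conditional mean at least $-C/d$ and conditional variance at most $C/d$. Chebyshev's inequality for the associated martingale shows that $\sum_{d>d_0}W_d\ge-C\log n$ with probability $1-O(1/\log n)$. Hence $M_{d_0}\ge n^{-C}M_n$ with probability $1-O(1/d_0)$.

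{\bf The last $d_0$ rows.} Let $V$ be the squared volume of the first $n-d_0$ rows of $A$. Project the last rows onto the orthogonal complement of these. Hadamard's inequality gives $M_{d_0}\le V(bd_0/n)^{d_0}$.

By Theorem \ref{theorem:LTV}, with probability $1-O(1/d_0)$ each of the last $d_0$ rows of $X$ is at distance at least $d_0^{-2}$ from the span of all the other rows. On this event,
$$M_0\ge V(d_0^{-4}/n)^{d_0}\ge(bd_0^5)^{-d_0}M_{d_0}\ge M_{d_0}/n.$$
This completes the lower bound. It also shows that
$$\tfrac12n^{-C/2}\sqrt{\per S}\le\E|\det X|\le\sqrt{\per S},$$
which gives the last assertion of the theorem.

\begin{remark}\label{remark:fourth}
The theorem fails if one only bounds the $p$-th moments for some $2<p<4$. Let $\delta=n^{-p/2}$. Take iid symmetric entries of variance one, equal to $\pm10\sqrt n$ with probability $\delta$ and to $\pm s$ otherwise. Their $p$-th moments are bounded, and $1/2\le s^2\le1-50\delta n$ for large $n$. With probability $1-o(1)$ the number $h$ of large entries satisfies $h\le2\delta n^2\le n/2$. Given their positions, the expectation of $(\det X)^2$ is at most
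$$\sum_j\binom hj(100n)^js^{2(n-j)}(n-j)!\le s^{2n}401^hn!\le e^{-38\delta n^2}n!.$$
So $(\det X)^2\le\exp(-n^{2-p/2})\per S$ with probability $1-o(1)$.
\end{remark}

\appendix

\section{Proof of Lemmas \ref{lemma:smallball}, \ref{lemma:HW} and \ref{lemma:volume}}\label{section:appendix}

{\bf Proof of Lemma \ref{lemma:smallball}.} For (i) we follow Ball's argument for sections of the cube \cite{Ball}. Let $E$ be the kernel of $y\mapsto y\Phi$, and let $c_i$ be the squared length of the projection of $e_i$ onto $E$. Then $\sum_i(1-c_i)=m$. If $p_i$ is the density of the $i$-th coordinate of $x$, the density of $x\Phi$ at $a\Phi$ is
$$\int_E\prod_ip_i(a_i+y_i)\,dy\le B^m\int_E\prod_{c_i>0}p_i(a_i+y_i)^{c_i}dy\le B^m\prod_{c_i>0}c_i^{-\beta c_i/2}\le(eB)^m.$$
The middle step is the geometric Brascamp--Lieb inequality \cite{Barthe}. It states that $\int_E\prod_ig_i(P_iy)^{c_i}dy\le\prod_i(\int g_i)^{c_i}$ whenever the orthogonal projections $P_i$ satisfy $\sum_ic_iP_i=I_E$. We apply it to the $\F$-lines spanned by the projections of the $e_i$. The last step uses $c_i^{-c_i}\le e^{1-c_i}$.

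For (ii) it suffices to prove that $\P(\|P(x+a)\|\le t\sqrt d)\le(Ct)^d$ for all $t>0$, and then integrate. When $\F=\C$ this follows from (i) and the volume of a ball.

When $\F=\R$, choose $a'\in\R^n$ so that $Pa'$ is the point of $P\R^n$ nearest to $Pa$. Then
$$\|P(x+a)\|^2\ge\|P(x+a')\|^2=\langle(\operatorname{Re}P)(x+a'),x+a'\rangle.$$
Since $\operatorname{Re}P=(P+\bar P)/2\ge P/2$, the real matrix $\operatorname{Re}P$ has at least $d$ eigenvalues not less than $1/2$. Apply (i) to $d$ corresponding eigenvectors.

\medskip
{\bf Proof of Lemma \ref{lemma:HW}.} By Cauchy--Schwarz we may treat the linear and the quadratic parts separately. The linear part is a sum of independent centered subgaussian variables. For real $x$, the bound for the quadratic part is the Hanson--Wright inequality, in the Laplace transform form proved in \cite{RV-HW}.

For complex $x=x'+ix''$, write $H=H'+iH''$ with $H'$ real symmetric and $H''$ real antisymmetric. Then
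$$\langle Hx,x\rangle=\langle H'x',x'\rangle+\langle H'x'',x''\rangle-2\sum_{i\ne j}H''_{ij}x'_ix''_j.$$
The last sum is four times the average over $J\subset[n]$ of $\sum_{i\in J,j\notin J}H''_{ij}x'_ix''_j$. Each of these is a quadratic form in independent real variables. The real case, with the inequalities of Jensen and H\"older, gives the result.

\medskip
{\bf Proof of Lemma \ref{lemma:volume}.} Let $g_1,g_2$ be independent with density $e^{-\pi\|g\|_{HS}^2}$ on $\F^{m\times m}$. The density of $g_1^{-1}g_2$ at $T$ is
$$\int|\det g|^{\beta m}e^{-\pi\tr g(I+TT^*)g^*}dg=\omega(T)\,\E|\det g_1|^{\beta m}.$$
Hence $\int\omega=1/\E|\det g_1|^{\beta m}$. We have $\E|\det g_1|^2=m!(\beta/2\pi)^m$, so Jensen's inequality gives the first bound when $\beta m\ge2$. The case $\beta m=1$ is immediate.

The density of $g_1$ is at most one, and $\|g_1\|\le C\sqrt m$ with probability at least $1/2$. By scaling, an operator norm ball of radius $1/2$ has measure at least $(c/m)^{\beta m^2/2}$. The open ball of this radius about $\frac32I$ lies in the set under consideration.

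\end{document}
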